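\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bfP}{\mathbb{P}}
\newcommand{\ma}{\mathbf}
\newcommand{\mcal}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\sfl}{\mathsf{\Lambda}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}

\begin{document}

\title{Rational points on non-singular cubic surfaces:\\ beyond the exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
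We prove that a non-singular cubic surface over $\Q$ with a Galois-stable set
of four skew lines has $O(B^{4/3-\delta})$ non-trivial rational points of
height at most $B$, for an absolute constant $\delta>0$. This applies to every
split surface and to the Fermat cubic, and improves on Heath-Brown's exponent $4/3$.
\end{abstract}

\section{Introduction}

Let $X\subset\bfP^3$ be a non-singular cubic surface defined over $\Q$, and let
$U$ be the complement of its $27$ lines. Our aim is to bound the counting function
$$
N_{U,H}(B)=\#\{x\in U(\Q): H(x)\leq B\},
$$
where $H(x)=\max|x_i|$ if $x$ has coprime integer coordinates $x_1,\ldots,x_4$.
When $X(\Q)$ is non-empty, Manin's conjecture \cite{fmt} asserts that
$$
N_{U,H}(B)\sim c_{X,H}B(\log B)^{\mathrm{rk}\,\mathrm{Pic}X-1}
$$
for some $c_{X,H}>0$.

The analogous conjecture is well understood for several singular cubic surfaces.
Heath-Brown \cite{cayley} found the order of magnitude of the counting function
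for the Cayley cubic, and Browning \cite{d4} did the same for a surface of type
$D_4$. Le Boudec \cite{leb} has since obtained the asymptotic formula for the
second of these, and the first is the subject of a recent preprint of Zhao
\cite{zhao}. For non-singular surfaces there is no example for which even the
bound $O(B^{1+\ve})$ is known. Slater and Swinnerton-Dyer \cite{ssd} proved a
lower bound of the conjectured order when $X$ contains two skew rational lines,
and Salberger \cite{sal} has the upper bound $O(B^{12/7+\ve})$ in general.
The strongest upper bound is Heath-Brown's estimate
\begin{equation}\label{hb}
N_{U,H}(B)\ll_{X,\ve}B^{4/3+\ve},
\end{equation}
proved in 1997 for surfaces with three coplanar rational lines \cite{hb97}, and
extended to number fields in \cite{broberg,bsj}. Heath-Brown \cite{hb98} also
showed that \eqref{hb} holds for every $X$ under a hypothesis on the ranks of
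elliptic curves. The survey \cite{survey} gives further background.

Both proofs of \eqref{hb} cover the points by about $B^{4/3}$ curves, and allow
at least one point on each. To do better one has to show that most of the curves
carry no point of height at most $B$. Salberger has announced a gain of this kind
for split del Pezzo surfaces of degree $2$ (see \cite[\S1]{bsj}). As far as we
know, however, no exponent below $4/3$ has been obtained for any non-singular
cubic surface over $\Q$. Our main result provides one.

\begin{thm}\label{main}
Suppose that $X$ contains four pairwise skew lines which are permuted by
$\mathrm{Gal}(\overline{\Q}/\Q)$. Then
$$
N_{U,H}(B)\ll_X B^{4/3-\delta},\qquad \delta=10^{-23}.
$$
\end{thm}

We have not tried to optimise $\delta$, and the theorem remains far from Manin's
conjecture. Its hypothesis holds whenever all the lines of $X$ are rational.
It also holds for the Fermat cubic $x_1^3+x_2^3+x_3^3+x_4^3=0$, on taking the lines
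$$
x_1+\zeta x_2=x_3+\zeta x_4=0,\qquad x_1+\zeta x_3=x_2+\zeta^2x_4=0,
$$
where $\zeta$ runs over the two primitive cube roots of unity. An irrational line
has at most one rational point. Summing over the greatest common divisor of the
variables, we therefore obtain the following consequence.

\begin{cor}
The equation $x_1^3+x_2^3=x_3^3+x_4^3$ has $O(B^{4/3-\delta})$ solutions in positive
integers $x_i\leq B$ with $\{x_1,x_2\}\neq\{x_3,x_4\}$. In particular, only
$O(x^{4/9-\delta/3})$ integers up to $x$ are sums of two positive cubes in two
essentially different ways.
\end{cor}

The earlier exponents for the last problem were $5/9+\ve$, due to Hooley
\cite{hooley} and reproved by Wooley \cite{wooley}, and $4/9+\ve$, due to
Heath-Brown \cite{hb97}.

The proof of Theorem \ref{main} has two ingredients. The first, in \S\ref{quad},
is a passage from $X$ to a quadric, by contracting the four given lines and one
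more. A rational point $x$ determines an ideal $\fe$ in a quartic algebra, which
records the congruences between $x$ and the first four centres. In the critical
range there are about $B^{4/3}$ possible ideals, each of which arises from very
few points. We show that the proximity of $x$ to the fifth centre produces an
unusually short vector in a lattice of rank $15$ that depends only on $\fe$.

If the prime factors of $\fe$ were fixed, Schmidt's subspace theorem would confine
such vectors to finitely many subspaces. The second ingredient, and the main new
idea, is Theorem \ref{sub} in \S\ref{short}. It gives this conclusion for almost
all $\fe$, with a power saving in the number of exceptions. To prove it we move
the modulus along a progression $e+kv$ and construct lattice vectors that are
polynomials in $k$. The leading coefficient of such a polynomial lies in the lattice
of modulus $v$. As a result, one well chosen modulus $v$ controls every progression
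with common difference $v$.

We use several established ideas. The filtration by order of vanishing, and the
argument of \S\ref{small}, come from the determinant method of Bombieri and Pila
\cite{bp} and Heath-Brown \cite{annals}. Such filtrations were combined with the
subspace theorem by Corvaja and Zannier \cite{cz}. The reduction to semistable
filtrations is taken from Faltings and W\"ustholz \cite{fw}, and the Wronskian in
\S\ref{good} is the classical device for function fields. The subspace theorem itself
is not needed.

\section{Preliminary estimates}\label{prelim}

We write $|\y|$ for the Euclidean length of a vector, and $\|\alpha\|$ for the largest
modulus of a conjugate of an algebraic number $\alpha$. Distances in complex projective
space are measured by
$$
\dist([\z],[\z'])=\frac{|\z\wedge\z'|}{|\z||\z'|}.
$$
Implied constants may depend on $\ve>0$ and on all fixed data, such as surfaces, number
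fields and linear forms. The value of $\ve$ may change from line to line.

\subsection{Conics and conic bundles}

We shall use the following result of Browning and Heath-Brown \cite[Corollary 2]{bhb}.

\begin{lem}\label{conic}
Let a ternary quadratic form have an integer matrix with determinant $f\neq0$, and let
$f_0$ be the greatest common divisor of the $2\times2$ minors. The number of its primitive
integer zeros with $|x_i|\leq B_i$, where $B_i\geq1$, is
$$
\ll\Big(1+\Big(\frac{B_1B_2B_3f_0^{3/2}}{|f|}\Big)^{1/3}\Big)d(|f|),
$$
where $d(\cdot)$ is the divisor function and the implied constant is absolute.
\end{lem}

If $L\subset X$ is a rational line, the planes through $L$ define a conic bundle
$X\to\bfP^1$. Let $T_L(x)$ be the height of the image of $x$. The next estimate is
the one underlying \eqref{hb}, and we include the short proof (compare \cite{bsj}).

\begin{lem}\label{bundle}
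There are $O(B^\ve(T^2+B))$ points $x\in U(\Q)$ with $H(x)\leq B$ and $T_L(x)\leq T$.
\end{lem}

\begin{proof}
We may suppose that $L$ is the line $x_1=x_2=0$. Write $(x_1,x_2)=(su,tu)$ with $(s,t)$
primitive. Then $(u,x_3,x_4)$ is a primitive zero of a quadratic form whose determinant
is a binary quintic $f(s,t)$. Since $X$ is non-singular, $f$ has distinct roots and the
quadratic form always has rank at least $2$. Its $2\times2$ minors therefore have no
common root, so that $f_0\ll1$. Moreover $f(s,t)\neq0$ for points of $U$.

Consider the pairs with $S\leq\max\{|s|,|t|\}<2S$, where $S\leq\min\{B,T\}$. By
Lemma~\ref{conic}, each contributes $O(B^\ve(1+BS^{-1/3}|f(s,t)|^{-1/3}))$.
If $|f(s,t)|\leq Z$ then $[s,t]$ is within $O(Z/S^5)$ of a root of $f$. Distinct points
$[s,t]$ are at distance $\gg S^{-2}$, so there are $O(1+Z/S^3)$ such pairs. Summing over
dyadic values $1\leq Z\ll S^5$ gives $\sum|f(s,t)|^{-1/3}\ll S^{1/3}$. The total is
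$O(B^\ve(S^2+B))$, and it remains to sum over dyadic $S$.
\end{proof}

\subsection{Well spaced real points}

\begin{lem}\label{pack}
Let $Y\subset\bfP^3$ be a fixed non-singular real quadric. Let $\mcal S\subset Y(\R)$ lie in
a ball of radius $r$, and suppose that its points are at mutual distance $\gg1/M$. Then
$\#\mcal S\ll1+r^2M^2$. If $\mcal S$ lies on the curve cut out on $Y$ by a real cubic form,
then $\#\mcal S\ll1+rM$, uniformly in the cubic form.
\end{lem}

\begin{proof}
The first bound follows by comparing areas. For the second we may suppose that $\mcal S$ lies
in a bounded part of one of the standard affine charts, and in a cube of side $O(r)$.
Divide this cube by $O(1+rM)$ planes into cells, each containing at most one point of $\mcal S$.
We choose the planes to contain no component of the curve. By B\'ezout's theorem they meet
the curve in $O(1+rM)$ points altogether. A cell which meets the curve either has one of
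these points on its boundary, or contains a whole connected component of the real affine
curve. There are $O(1)$ such components, by \cite{milnor}.
\end{proof}

\subsection{Congruence lattices}\label{cong}

Let $F=F_1\times\cdots\times F_g$ be a product of number fields. Let $d_i$ be the degree of
$F_i$ and $\fo_i$ its ring of integers, and put $d=\sum d_i$ and $\fo=\prod\fo_i$. By an ideal
we mean a tuple $\fe=(\fe_i)$ of non-zero ideals $\fe_i\subseteq\fo_i$. Its norm is
$\Nm\fe=\prod\Nm\fe_i$, and there are $O(Q^{1+\ve})$ ideals of norm at most $Q$.

There are $d$ homomorphisms $\sigma:F\to\overline{\Q}$, with images in a fixed Galois number
field. We write $\sigma\fe$ for the integral ideal of that field generated by the image of $\fe$.
Given a positive integer $\Delta$, we say that $\fe$ is \emph{$\Delta$-separated} if
$\Delta\in\sigma\fe+\tau\fe$ whenever $\sigma\neq\tau$.

For each $i$, fix independent linear forms $\ell_{i1},\ldots,\ell_{in}$ in $n$ variables over
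$\fo_i$, and integer weights $0\leq w_{ij}\leq w$, where $w\geq1$. We call these data a
\emph{system}. Put $W_i=\sum_jw_{ij}$, and define
$$
\sfl(\fe)=\{\y\in\Z^n:\ell_{ij}(\y)\in\fe_i^{w_{ij}}\text{ for all }i,j\},\qquad
D(\fe)=\prod_i(\Nm\fe_i)^{W_i}.
$$
For $e\in\fo$ we define $\sfl(e)$ and $D(e)$ in the same way, with $e_i\fo_i$ in place of $\fe_i$.

\begin{lem}\label{index}
Let $\Delta$ be fixed and let $\fe$ be $\Delta$-separated.
\begin{enumerate}
\item[(i)] Let $A_i\geq0$ be integers. If $m\in\Z$ lies in $\fe_i^{A_i}$ for every $i$, then
$\prod_i(\Nm\fe_i)^{A_i}$ divides $\Delta^{\sum d_iA_i}m$.
\item[(ii)] Independent vectors $\y_1,\ldots,\y_n\in\sfl(\fe)$ satisfy
$|\det(\y_1,\ldots,\y_n)|\gg D(\fe)$.
\item[(iii)] If $\sfl(\fe)$ contains $n$ independent vectors of length at most $A$, then all its
non-zero vectors have length $\gg D(\fe)A^{1-n}$.
\end{enumerate}
\end{lem}

\begin{proof}
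At any prime of the Galois field, at most one of the ideals $\sigma\fe$ has larger valuation
than $\Delta$. This gives (i), since $\Nm\fe_i$ generates the product of the conjugates of $\fe_i$.
For (ii), note that $\det(\ell_{ij}(\y_l))_{j,l}\in\fe_i^{W_i}$. Hence a fixed non-zero integer
multiple of $\det(\y_1,\ldots,\y_n)$ lies in every $\fe_i^{W_i}$, and (i) applies. For (iii),
complete a given non-zero vector to an independent set using $n-1$ of the vectors of length at
most $A$, and apply (ii).
\end{proof}

\section{Short vectors in the lattices $\sfl(\fe)$}\label{short}

We retain the notation of \S\ref{cong}. One expects the successive minima of $\sfl(\fe)$ to have
size about $D(\fe)^{1/n}$, unless there is a fixed subspace in which the congruences are unusually
easy to satisfy. In this section we prove the following statement to that effect.

\begin{thm}\label{sub}
Fix a system, a positive integer $\Delta$ and $0<\eta\leq1$. Put
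$$
\kappa=\frac{\eta^2}{100(dnw)^6}.
$$
There is a finite union $\mcal T$ of proper subspaces of $\Q^n$ with the following property.
For any $Q\geq1$, there are only $O(Q^{1-\kappa})$ ideals $\fe$ which are $\Delta$-separated, have
$\Nm\fe\leq Q$, and are such that $\sfl(\fe)$ contains a vector $\y\notin\mcal T$ with
$$
|\y|\leq D(\fe)^{1/n}Q^{-\eta}.
$$
\end{thm}

Fix an integer $J\geq7(dnw)^3$ and integers $0\leq r_i\leq J^2$. Implied constants may depend on
these. Let $V_i^{(u)}$ be the $F_i$-span of the forms $\ell_{ij}$ with $w_{ij}\geq u$. For a
space $V$ of linear forms on $\Q^n$, put
$$
\deg V=\sum_id_ir_i\sum_{u\geq1}\dim_{F_i}\big((V\otimes F_i)\cap V_i^{(u)}\big).
$$
The space of all linear forms has degree $n\mu$, where
$$
\mu=\frac1n\sum_id_ir_iW_i.
$$
We call $\mu$ the \emph{slope}. The system is \emph{semistable}, for the given $r_i$, if
$\deg V\leq\mu\dim V$ for every $V$.

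We shall repeatedly use the following remark. Suppose that a set of vectors in $\Q[t]^n$ spans a
proper subspace of $\Q(t)^n$. Then their leading coefficients lie in a proper subspace of $\Q^n$,
since $n$ vectors with independent leading coefficients have non-zero determinant.

\subsection{One good modulus}\label{good}

Choose generators $\theta_i\in\fo_i$ of the fields $F_i$, with distinct minimal polynomials. For
a large integer $K$, define $v\in\fo$ by
$$
v_i=(K+\theta_i)^{r_i}.
$$
Every conjugate of $v_i$ has modulus $\asymp K^{r_i}$.

\begin{lem}\label{witness}
If the system is semistable, every non-zero vector of $\sfl(v)$ has length $\gg K^{\mu-dn^3}$.
\end{lem}

\begin{proof}
Let $\mcal M_0$ be the space of $\y\in\Q[t]^n$ such that $(t+\theta_i)^{r_iw_{ij}}$ divides
$\ell_{ij}(\y)$ in $F_i[t]$ for all $i,j$. We first show that each non-zero $\y\in\mcal M_0$ satisfies
\begin{equation}\label{degree}
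\deg\y\geq\mu-c,\qquad c=d(n-1)/2.
\end{equation}
Let $S\subseteq\Q^n$ be the span of the coefficients of $\y$, let $m=\dim S$, and let $V$ be the
annihilator of $S$. The coordinates of $\y$ in a basis of $S$ are $m$ linearly independent
polynomials. Their Wronskian $\Omega\in\Q[t]$ is non-zero and has degree at most $m\deg\y$.

For each $i$, select $m$ of the forms $\ell_{ij}$ which are independent on $S\otimes F_i$, choosing
them greedily in order of decreasing weight. The sum of their weights is
$$
\omega_i=\sum_{u\geq1}\Big(\dim V_i^{(u)}-\dim\big((V\otimes F_i)\cap V_i^{(u)}\big)\Big).
$$
Semistability gives $\sum_id_ir_i\omega_i=n\mu-\deg V\geq m\mu$. The Wronskian of the selected
polynomials $\ell_{ij}(\y)$ is a non-zero constant multiple of $\Omega$. Hence $\Omega$ vanishes to
order at least $r_i\omega_i-m(m-1)/2$ at $-\theta_i$, and at each of its conjugates. It follows that
$m\deg\y\geq m\mu-dm(m-1)/2$, which proves \eqref{degree}.

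Now put $l=\lfloor\mu+(n-1)c\rfloor$. As $\mcal M_0$ is defined by $n\mu$ linear conditions over
$\Q$, its elements of degree at most $l$ form a space of dimension at least $n(l+1-\mu)$. If they
spanned a proper subspace of $\Q(t)^n$, then \eqref{degree} and the remark on leading coefficients
would bound this dimension by $(n-1)(l+1-\mu+c)$. That is impossible, because $l+1-\mu>(n-1)c$.

Thus $\mcal M_0$ contains $n$ vectors of degree at most $l$ which are independent over $\Q(t)$. We
take them to have integer coefficients. Since $t+\theta_i$ is monic, the divisibility conditions then
hold in $\fo_i[t]$. Putting $t=K$, with $K$ large, we obtain $n$ independent vectors in $\sfl(v)$ of
length $O(K^{\mu+(n-1)c})$. The differences between the conjugates of $(K+\theta_i)_i$ are non-zero and
do not depend on $K$, so $v\fo$ is $\Delta'$-separated for a fixed $\Delta'$. As
$D(v)\asymp K^{n\mu}$ and $(n-1)^2c\leq dn^3$, the result follows from Lemma~\ref{index}(iii).
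\end{proof}

\subsection{Moduli in arithmetic progression}

The next lemma transfers the information about $v$ to moduli with no special structure.

\begin{lem}\label{line}
Suppose that the system is semistable and that $K$ is large. Let $e\in\fo$ satisfy
$\|e_i\|\ll K^{r_i+2}$ for all $i$. Then, for all but at most $nJ$ of the integers $0\leq k<K$, the
lattice $\sfl(e+kv)$ contains $n$ independent vectors of length at most
$$
K^{\mu+6nd^2w^2J}.
$$
\end{lem}

\begin{proof}
Put $b=5nd^2w^2J$, so that $b\leq J^2$, and let $A=K^{\mu+b}$. Write
$$
\phi_{ij}(t)=(e_i+tv_i)^{w_{ij}}.
$$
Let $\mcal M$ be the group of $\y\in\Z[t]^n$ of degree less than $J$ such that
$\ell_{ij}(\y)\in\phi_{ij}\fo_i[t]$ for all $i,j$. Let $\mcal S$ be the set of its elements whose
coefficients have all entries in $[-A,A]$. We claim that $\mcal S$ spans $\Q(t)^n$.

We begin with a lower bound for $\#\mcal S$. There are at least $A^{nJ}$ vectors $\y\in\Z[t]^n$ of
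degree less than $J$ whose coefficients have entries in $[0,A]$. We estimate the number of classes
modulo $\phi_{ij}\fo_i[t]$ that the polynomials $\ell_{ij}(\y)$ can occupy. The leading coefficient
$u=v_i^{w_{ij}}$ of $\phi_{ij}$ has conjugates of comparable size, and the other coefficients have size
$O(K^{2w}\|u\|)$. Fix representatives of $\fo_i/u\fo_i$ of size $O(\|u\|)$. Working down from the top
degree, subtract multiples of $\phi_{ij}$ from $\ell_{ij}(\y)$ until every coefficient in degree at least
$w_{ij}$ is one of these representatives.

There are at most $J$ steps. If the coefficients have size at most $Z\geq\|u\|$ before a step, they have
size $O(K^{2w}Z)$ after it. Since $\mu\leq dwJ^2$, we may start with $Z\ll K^{2dwJ^2}$. The $w_{ij}$ lowest
coefficients therefore end with size $O(K^{4dwJ^2})$. Hence the number of classes is
$$
\ll K^{d_ir_iw_{ij}J}\cdot K^{4d_idw^2J^2}.
$$
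The product of these bounds over $i$ and $j$ is $K^{n\mu J+4nd^2w^2J^2}$. Two vectors which give the same
classes differ by an element of $\mcal S$, so the pigeonhole principle yields
\begin{equation}\label{lower}
\#\mcal S\gg K^{nbJ-4nd^2w^2J^2}=K^{(n-1)bJ+nd^2w^2J^2}.
\end{equation}

Suppose now that $\mcal S$ spans a proper subspace of $\Q(t)^n$. The leading coefficients of the polynomial
vectors in that subspace lie in a proper subspace $S_0$ of $\Q^n$. The key point is that the leading
coefficient of any non-zero element of $\mcal M$ belongs to $\sfl(v)$, since $\phi_{ij}$ has leading
coefficient $v_i^{w_{ij}}$. Thus if two elements of $\mcal S$ agree in all degrees above $l$, their
coefficients of $t^l$ differ by an element of $S_0\cap\sfl(v)$. By Lemma~\ref{witness}, once the higher
coefficients are given there are $O(K^{(n-1)(b+dn^3)})$ possibilities for the coefficient of $t^l$. It
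follows that
$$
\#\mcal S\ll K^{(n-1)bJ+dn^4J}.
$$
Since $J>n^3$, this contradicts \eqref{lower} for large $K$, and the claim is proved.

Take $n$ elements of $\mcal S$ with non-zero determinant. This determinant is a polynomial of degree less
than $nJ$. Whenever $0\leq k<K$ is not one of its roots, the values of our vectors at $t=k$ are independent
elements of $\sfl(e+kv)$. Their lengths are $O(AK^{J-1})$, which is satisfactory.
\end{proof}

\subsection{Proof of Theorem \ref{sub}}

We may assume that $Q$ is large. Take
$$
J=\lceil7(dnw)^3/\eta\rceil,\qquad K=\lceil Q^{1/J^2}\rceil.
$$
Split the ideals into $O((\log Q)^d)$ classes according to the powers of two $M_i$ for which
$M_i\leq(\Nm\fe_i)^{1/d_i}<2M_i$. Note that $\prod M_i^{d_i}\leq Q$. Since $1/J^2>\kappa$, it suffices to
show that each class contains $O(Q/K)$ ideals of the kind described in the theorem.

Let $I=\{i:M_i\geq K\}$. If $I$ is empty then the class has $O(K^d)$ members, which is acceptable.
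Otherwise, for $i\in I$, define $r_i\in[0,J^2]$ by
$$
K^{r_i+1}\leq M_i<K^{r_i+2}.
$$
We discard the congruences with $i\notin I$, and let $\mu$ be the slope of the remaining system. Then
$D(\fe)^{1/n}\ll K^{\mu+2dw}$, so the vectors in the theorem satisfy
\begin{equation}\label{tooshort}
|\y|\ll K^{\mu+2dw-\eta J^2}.
\end{equation}

Next we pass to a semistable system. Choose a non-zero space $V$ of rational linear forms for which
$\mu'=\deg V/\dim V$ is maximal. Then $\mu'\geq\mu$. We make one such choice for each of the finitely many
possibilities for $I$ and $(r_i)$, and let $\mcal T$ be the union of the annihilators of the chosen spaces.
Let $f_1,\ldots,f_{n'}$ be a basis of $V$ with integer coefficients, and put
$\y'=(f_1(\y),\ldots,f_{n'}(\y))$. If $\y\notin\mcal T$ then $0<|\y'|\ll|\y|$.

For $i\in I$ choose a basis $\ell'_{ij}$ of $V\otimes F_i$ adapted to the filtration by the spaces
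$(V\otimes F_i)\cap V_i^{(u)}$, with corresponding weights $w'_{ij}\leq w$. After scaling, $\ell'_{ij}$ is an
$\fo_i$-linear combination of the $f_l$, and also of those original forms $\ell_{il}$ whose weight is at
least $w'_{ij}$. We obtain a semistable system in $n'\leq n$ variables, of slope $\mu'$. Write $\sfl'$ and
$D'$ for its lattices and their associated products of norms. Then $\y\in\sfl(\fe)$ implies $\y'\in\sfl'(\fe)$.

By Minkowski's theorem, each $\fe_i$ contains an element $e_i\neq0$ with $\|e_i\|\ll M_i$. The index of
$e_i\fo_i$ in $\fe_i$ is bounded, so there is a fixed positive integer $c$ with $c\fe_i\subseteq e_i\fo_i$.
Put $e=(e_i)_{i\in I}$. The ideal generated by $e$ is $c\Delta$-separated, and we have
$$
c^w\y'\in\sfl'(e),\qquad D'(e)\geq K^{n'\mu'}.
$$
Each $e$ arises from $O(1)$ tuples $(\fe_i)_{i\in I}$.

Call $e$ \emph{bad} if $\sfl'(e)$ does not contain $n'$ independent vectors of length at most
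$K^{\mu'+6nd^2w^2J}$. If $e$ is not bad, then Lemma~\ref{index}(iii) gives
$$
|\y|\gg K^{\mu-6(dnw)^2J}
$$
for every $\y\in\sfl(\fe)\setminus\mcal T$. This is incompatible with \eqref{tooshort} for large $K$, since
$\eta J^2\geq7(dnw)^3J$. It therefore remains to count the bad $e$ with $\|e_i\|\ll M_i$.

Every such $e$ can be written as $e'+kv$ for each of the $K$ integers $0\leq k<K$. Here $\|e'_i\|\ll M_i$,
because $K\|v_i\|\ll M_i$. There are $O(\prod_{i\in I}M_i^{d_i})$ possible $e'$. By Lemma~\ref{line}, each
of them gives a bad element for at most $nJ$ values of $k$. Hence the number of bad $e$ is
$O(K^{-1}\prod_{i\in I}M_i^{d_i})$. There are $O(M_i^{d_i})$ choices of $\fe_i$ for each $i\notin I$, so we
have $O(Q/K)$ ideals in total. This proves Theorem~\ref{sub}.

\section{Passage to a quadric}\label{quad}

From now on $X$ is as in Theorem \ref{main}, with skew lines $E_1,\ldots,E_4$. Contracting these lines gives
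a del Pezzo surface of degree $7$, whose three exceptional curves form a chain. The middle curve is defined
over $\Q$. It misses the four contracted points, because $X$ has no curve of self-intersection less than $-1$.
Thus it corresponds to a rational line $L\subset X$ which is skew to every $E_i$.

Contracting $L$ as well, we obtain a morphism $\pi:X\to Y$ over $\Q$, where $Y$ is geometrically
$\bfP^1\times\bfP^1$. Let $P_0=\pi(L)$ and $P_i=\pi(E_i)$. Since $P_0$ is rational, the class $\mcal O(1,1)$ is
defined over $\Q$ and embeds $Y$ as a quadric $G(\z)=0$ in $\bfP^3$, with $G\in\Z[z_0,\ldots,z_3]$. No line of
$Y$ contains two of the points $P_0,\ldots,P_4$, again because $X$ has no curve of self-intersection less than $-1$.

Let $h=\pi^*\mcal O(1,1)$ and $E=E_1+\cdots+E_4$, so that $-K_X=2h-L-E$. The classes $E_i^*=h-E+E_i$ have
self-intersection $-1$ and degree $1$, and so they are lines. They are pairwise skew, skew to $L$, and permuted
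by the Galois group. Their sum is $E^*=4h-3E$. The class $-K_X+L+E^*=6h-4E$ is divisible by $2$, so the
contraction of $L$ and the $E_i^*$ is also a quadric. Thus $E$ and $E^*$ play symmetric roles, with the same line $L$.

For a divisor $D$ over $\Q$, let $H_D$ be a multiplicative Weil height on $X(\Q)$. Given $x\in U(\Q)$, choose a
primitive vector $\z\in\Z^4$ representing $\pi(x)$, and put $R=R(x)=|\z|$. The relations between our divisor
classes show that
\begin{equation}\label{heights}
R^2\asymp HH_LH_E,\qquad H_EH_{E^*}\asymp(HH_L)^2,\qquad T_LH_L\asymp H.
\end{equation}

We choose coordinates so that $P_0=[1,0,0,0]$. If $Y$ contains a rational line we call it \emph{split}, and we
then take $G=z_0z_3-z_1z_2$. In that case $\z=(s_1s_2,s_1t_2,t_1s_2,t_1t_2)$ with primitive pairs $(s_j,t_j)$, and
$R=T_1T_2$, where $T_j=|(s_j,t_j)|$. Each ruling of $Y$ gives a pencil of conics on $X$, so $T_j\asymp T_{L_j}$ for
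some rational line $L_j$. Define
$$
R^*=\begin{cases}\max\{T_1,T_2\}^2,&\text{if $Y$ is split},\\R,&\text{otherwise}.\end{cases}
$$

The points $P_1,\ldots,P_4$ are the conjugates of a single point $[\ma p]\in Y(F)$, where $F$ is a product of
number fields of total degree $4$ and $\ma p\in\fo^4$. Let $\fe=\fe(x)$ be the ideal of $\fo$ generated by the
components of $\z\wedge\ma p$, and put
\begin{align*}
q&=\Nm\fe,&\rho&=\min_{1\leq i\leq4}\dist(\pi(x),P_i),\\
a&=\gcd(z_1,z_2,z_3),&\rho_0&=\dist(\pi(x),P_0).
\end{align*}
The divisors $L$ and $E_i$ are the scheme-theoretic inverse images of $P_0$ and $P_i$. The functoriality of
heights attached to closed subschemes \cite[\S2]{silverman} therefore gives $H_L\asymp a/\rho_0$ and
$H_E\asymp q/\prod_i\dist(\pi(x),P_i)$. As the $P_i$ are distinct, this means that
\begin{equation}\label{local}
H_L\asymp a/\rho_0,\qquad H_E\asymp q/\rho.
\end{equation}

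\begin{lem}\label{space}
There is a positive integer $\Delta$, independent of $x$, such that $\fe$ is $\Delta$-separated and
$\Delta\in\fe+a\fo$. If distinct points $x,x'\in U(\Q)$ have the same ideal $\fe$, and both satisfy $R^*\leq R_1$, then
$$
\dist(\pi(x),\pi(x'))\gg q/R_1.
$$
\end{lem}

\begin{proof}
Choose an integral linear form $f$ with $f(\z)=1$. Then
\begin{equation}\label{prop}
\ma p\equiv f(\ma p)\z\pmod{\fe}.
\end{equation}
Hence $\sigma\ma p\wedge\tau\ma p$ vanishes modulo $\sigma\fe+\tau\fe$, and $\ma p\wedge(1,0,0,0)$ vanishes modulo
$\fe+a\fo$. These vectors do not depend on $x$, and the points $P_0,\ldots,P_4$ are distinct. This proves the first assertion.

Let $\z'$ represent $\pi(x')$. Combining $\z\wedge\ma p\equiv\ma0$ with \eqref{prop} for $x'$, we find that
$p_l(\z\wedge\z')\equiv\ma0\pmod\fe$ for each component $p_l$ of $\ma p$. The $p_l$ generate an ideal containing a
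fixed positive integer. By Lemma~\ref{index}(i), it follows that $\z\wedge\z'$ is divisible by an integer $q'\gg q$.
We may therefore write $\z'=u\z+q'\ma w$, with $\ma w\in\Z^4$ and $u$ coprime to $q'$.

Suppose that $Y$ is not split, and put $\beta=G(\z+\z')$. Then $\beta\neq0$, since otherwise the rational line through
$\pi(x)$ and $\pi(x')$ would lie in $Y$. The identity $-u\beta=G(\z'-u\z)=q'^2G(\ma w)$ shows that $q'^2\mid\beta$. On
the other hand,
$$
|\beta|=|\z||\z'|\,\Big|G\Big(\frac{\z}{|\z|}\pm\frac{\z'}{|\z'|}\Big)\Big|
\ll R_1^2\dist(\pi(x),\pi(x'))^2,
$$
on making the appropriate choice of sign. This gives the required bound.

If $Y$ is split, the congruence $\z'\equiv u\z\pmod{q'}$ implies that $q'\mid s_jt_j'-t_js_j'$ for $j=1,2$. One of these
two integers is non-zero. Since the projections $Y\to\bfP^1$ are Lipschitz, the distance is $\gg q'/(T_jT_j')\geq q'/R_1$
for that $j$.
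\end{proof}

We now construct the short vector. The sections of $\mcal O(3,3)$ on $Y$ which vanish at $P_0$ form a space of dimension
$15$. Choose cubic forms $C_1,\ldots,C_{15}\in\Z[\z]$ whose restrictions to $Y$ are a basis for it, and put
$$
\y(x)=a^{-1}\big(C_1(\z),\ldots,C_{15}(\z)\big).
$$

\begin{lem}\label{vector}
There is a system over $F$, with $n=15$, $w=5$ and $D(\fe)=(\Nm\fe)^{42}$, such that every $x\in U(\Q)$ satisfies
$$
\y(x)\in\sfl(\fe(x)),\qquad|\y(x)|\ll R^3/H_L.
$$
\end{lem}

\begin{proof}
Each $C_l$ lies in the ideal $(z_1,z_2,z_3)$. Thus $\y(x)$ is an integer vector of length $O(R^3\rho_0/a)$, and the
bound follows from \eqref{local}.

Fix a factor $F_i$ of $F$, and let $P\in Y(F_i)$ be the corresponding component of $[\ma p]$. Filter the $F_i$-span of the
$C_l$ by order of vanishing at $P$ on $Y$. Over $\overline{\Q}$ we can choose coordinates $(\xi_1,\xi_2)$ on
$\bfP^1\times\bfP^1$ in which $P=(0,0)$ and $P_0=(\infty,\infty)$. Our space is then spanned by the monomials
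$$
\xi_1^\alpha\xi_2^\beta,\qquad0\leq\alpha,\beta\leq3,\quad(\alpha,\beta)\neq(3,3).
$$
Their orders of vanishing are at most $5$ and have sum $48-6=42$. The filtration is defined over $F_i$. Hence there are
independent linear forms $\ell_{ij}$ over $\fo_i$ such that $\Phi_{ij}=\ell_{ij}(C_1,\ldots,C_{15})$ vanishes at $P$ to order
$w_{ij}\leq5$, with $\sum_jw_{ij}=42$.

Let $\mcal I\subset F_i[\z]$ be the ideal generated by the components of $\z\wedge\ma p$. For some $m$, each form
$z_l^m\Phi_{ij}$ lies in $\mcal I^{w_{ij}}+(G)$. Clear denominators and evaluate at the primitive vector $\z$. We find a
fixed positive integer $c$ such that
$$
ca\,\ell_{ij}(\y(x))=c\,\Phi_{ij}(\z)\in\fe_i^{w_{ij}}.
$$
Lemma~\ref{space} gives $\Delta^5\in\fe_i^5+a\fo_i$, and so $c\Delta^5\ell_{ij}(\y(x))\in\fe_i^{w_{ij}}$. It remains to
multiply the forms $\ell_{ij}$ by $c\Delta^5$.
\end{proof}

To see what has been gained, consider the critical case $H_L\asymp B^{1/3}$ and $R\asymp q\asymp B^{4/3}$. Then
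$|\y(x)|\ll B^{55/15}$, whereas $D(\fe)^{1/15}\asymp B^{56/15}$.

\section{The upper bound}

Put $\delta=10^{-23}$ and assume that $B$ is large. We shall prove that
$$
N_{U,H}(B)\ll B^{4/3-2\delta+\ve},
$$
and we call any contribution of this size \emph{acceptable}.

By Lemma~\ref{bundle}, the points for which $T_{L'}\leq B^{2/3-\delta}$ for some rational line $L'$ make an acceptable
contribution, and we discard them. By the second relation in \eqref{heights}, every point satisfies $H_E\ll HH_L$ or
$H_{E^*}\ll HH_L$. By symmetry it suffices to count points of the first kind. For these, \eqref{heights} gives
\begin{equation}\label{first}
H_L\ll B^{1/3+\delta},\qquad H_E\ll BH_L\ll B^{4/3+\delta},\qquad R\ll B^{4/3+\delta}.
\end{equation}
If $Y$ is split then $T_1,T_2\gg B^{2/3-\delta}$, and $R^*/R=R/\min\{T_1,T_2\}^2$. Thus in all cases
\begin{equation}\label{star}
R^*\ll B^{3\delta}R.
\end{equation}

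Let $\mcal N=\mcal N(Q,\varrho,A)$ be the number of remaining points for which
$$
Q/2<q\leq Q,\qquad\varrho/2<\rho\leq\varrho,\qquad A/2<H_L\leq A.
$$
By \eqref{local} and \eqref{first}, there are $O((\log B)^3)$ dyadic choices of $Q,\varrho,A$ with $\mcal N\neq0$. It is
enough to show that $\mcal N$ is acceptable for each of them. From \eqref{heights}, \eqref{local} and \eqref{first} we have
$$
Q\ll\varrho AB,\qquad R\ll(ABQ/\varrho)^{1/2}.
$$
By Lemma~\ref{space} and \eqref{star}, the images in $Y$ of the points with a given ideal $\fe$ are at mutual distance
$\gg1/M_0$, where
$$
M_0=B^{3\delta}\Big(\frac{AB}{Q\varrho}\Big)^{1/2}.
$$
They lie in four balls of radius $\varrho$, so Lemma~\ref{pack} yields
$$
\mcal N\ll Q^{1+\ve}(1+\varrho^2M_0^2)\ll\varrho AB^{1+6\delta+\ve}.
$$
This is acceptable unless $\varrho A>B^{1/3-8\delta}$, as we now assume. Since $\varrho\ll1$ and $A\ll B^{1/3+\delta}$, we deduce that
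\begin{equation}\label{second}
A\gg B^{1/3-8\delta},\qquad\varrho\gg B^{-9\delta},\qquad R\ll R_0:=B^{2/3+5\delta}Q^{1/2}.
\end{equation}
Moreover $M_0\ll M$, where
\begin{equation}\label{M}
M=B^{2/3+8\delta}Q^{-1/2},\qquad QM^2=B^{4/3+16\delta}.
\end{equation}
Thus the points with a given ideal have images at mutual distance $\gg1/M$. Note that $M\gg1$, because $Q\ll B^{4/3+\delta}$.
Theorem~\ref{main} now follows from the next two results.

\begin{pro}\label{p1}
If \eqref{second} holds and $Q\geq B^{13/10}$, then $\mcal N$ is acceptable.
\end{pro}

\begin{pro}\label{p2}
If \eqref{second} holds and $Q<B^{13/10}$, then $\mcal N$ is acceptable.
\end{pro}

\subsection{Proof of Proposition \ref{p1}}

Lemma~\ref{vector} and \eqref{second} give
$$
|\y(x)|\ll R_0^3/A\ll B^{5/3+23\delta}Q^{3/2}.
$$
On the other hand,
$$
D(\fe)^{1/15}Q^{-1/100}\gg Q^{3/2}Q^{129/100}\geq B^{1.677}Q^{3/2}.
$$
Since $5/3+23\delta<1.677$, we have $|\y(x)|\leq D(\fe)^{1/15}Q^{-1/100}$ for large $B$. We apply Theorem~\ref{sub} with
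$d=4$, $n=15$, $w=5$ and $\eta=1/100$, for which $\kappa>10^{-21}=100\delta$.

If $\y(x)\in\mcal T$, then one of finitely many fixed non-zero combinations of the $C_l$ vanishes at $\pi(x)$. Hence $x$ lies on
a fixed curve in $X$. The lines have been removed, and an irreducible curve of degree at least $2$ in $\bfP^3$ has
$O(B^{1+\ve})$ rational points of height at most $B$, by \cite[Theorem 5]{annals}. These points therefore make an acceptable
contribution.

For the other points there are $O(Q^{1-\kappa})$ possible ideals $\fe(x)$. Each arises from $O(M^2)$ points, by
Lemma~\ref{pack}. In view of \eqref{M}, the contribution is
$$
\ll Q^{-\kappa}B^{4/3+16\delta}\leq B^{4/3-114\delta}.
$$
This proves Proposition~\ref{p1}.

\subsection{Proof of Proposition \ref{p2}}\label{small}

In this range $M>B^{1/60}$, so there is room to save a power of $B$ for each ideal separately. Consider first the points with
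$a<B^{3/10}$. By \eqref{local} and \eqref{second} they satisfy $\rho_0\ll B^{-1/30+8\delta}$. Lemma~\ref{pack} and \eqref{M}
bound their number by
$$
\ll Q^{1+\ve}\big(1+B^{-1/15+16\delta}M^2\big)\ll B^{13/10+\ve},
$$
which is acceptable.

Suppose now that $a\geq B^{3/10}$. Put $r=B^{1/100}/M<1$, and cover $Y(\R)$ by $O(r^{-2})$ balls of radius $r$ with centres on
$Y(\R)$. Take $15$ points $x_1,\ldots,x_{15}$ with the same ideal $\fe$, whose images lie in the same ball. We claim that
$$
\Theta=\det\big(\y(x_1),\ldots,\y(x_{15})\big)
$$
vanishes.

Fix an identification of $Y(\C)$ with $\bfP^1(\C)\times\bfP^1(\C)$. Make a unitary change of coordinates in each factor, so that
the centre of the ball is $([1,0],[1,0])$. Each $C_l$ is then a linear combination, with bounded coefficients, of the $16$ monomials
of bidegree $(3,3)$. At our points these monomials have sizes $O(R_0^3r^{\alpha+\beta})$, for $0\leq\alpha,\beta\leq3$. Any $15$ of
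the exponents $\alpha+\beta$ have sum at least $42$. The Cauchy--Binet formula therefore gives
$$
\Theta\ll(R_0^3B^{-3/10})^{15}r^{42}.
$$
We have $R_0r/Q\leq B^{1/100}$ and $R_0^3\leq B^{79/20+15\delta}$, whence
$$
\frac{\Theta}{Q^{42}}\ll R_0^3B^{-9/2}\Big(\frac{R_0r}{Q}\Big)^{42}\ll B^{-13/100+15\delta}.
$$
If $\Theta$ were non-zero, Lemmas~\ref{index}(ii) and~\ref{vector} would give $|\Theta|\gg Q^{42}$. This proves the claim for large $B$.

It follows that, for a given ideal and a given ball, the vectors $\y(x)$ lie in a proper subspace of $\Q^{15}$. The points $\pi(x)$
thus lie on the curve cut out on $Y$ by a non-zero combination of the $C_l$. By Lemma~\ref{pack} there are $O(rM)$ of them. Summing
over the balls and the ideals, we obtain the contribution
$$
\ll Q^{1+\ve}r^{-1}M=Q^{1+\ve}M^2B^{-1/100}\ll B^{4/3-1/100+16\delta+\ve},
$$
which is acceptable. This completes the proof of Proposition~\ref{p2}, and with it that of Theorem~\ref{main}.

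\end{document}
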